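# Torsion vanishing for Shimura varieties by stationary phase

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short proof of the torsion vanishing theorem of Hamann and Lee. It works for all Shimura varieties of Hodge type and all primes $\ell\ne p$. A regular nilpotent element defines characters of deep congruence subgroups at $p$. The associated local systems are acyclic away from one fibre of the Hodge–Tate period map, so their cohomology is computed on a single affinoid, where Artin vanishing applies. Macdonald's formula then gives the theorem.

## 1. Introduction

### 1.1. The theorem

Fix distinct primes $p,\ell$, put $\Lambda=\overline{\mathbb F}_\ell$, and fix $\sqrt p\in\Lambda$. Let $(\mathbf G,\mathsf X)$ be a Shimura datum of dimension $d$, and put $G=\mathbf G_{\mathbb Q_p}$. Shimura varieties are taken over an algebraically closed field of characteristic zero.

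Suppose that $G$ is unramified and $K\subset G(\mathbb Q_p)$ is hyperspecial. A maximal ideal $\mathfrak m$ of $\Lambda[K\backslash G(\mathbb Q_p)/K]$ gives an unramified parameter $\phi_{\mathfrak m}:W_{\mathbb Q_p}\to{}^LT(\Lambda)$, and hence an action of $W_{\mathbb Q_p}$ on $\hat{\mathfrak g}/\hat{\mathfrak t}$. Hamann and Lee call $\mathfrak m$ *generic* if $R\Gamma(W_{\mathbb Q_p},\hat{\mathfrak g}/\hat{\mathfrak t})=0$. (Their representations $\alpha_{\rm Ad}$ are the summands of $\hat{\mathfrak g}/\hat{\mathfrak t}$.) We call $\mathfrak m$ *weakly generic* if $H^2(W_{\mathbb Q_p},\hat{\mathfrak g}/\hat{\mathfrak t})=0$.

**Theorem 1.** *Let $(\mathbf G,\mathsf X)$ be of Hodge type, with $G$ unramified, $K$ hyperspecial and $K^pK$ neat. If $\mathfrak m$ is weakly generic, then*
$$H^i(\mathrm{Sh}_{K^pK},\Lambda)_{\mathfrak m}=0\ \text{ for } i<d,\qquad H^i_c(\mathrm{Sh}_{K^pK},\Lambda)_{\mathfrak m}=0\ \text{ for } i>d.$$

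PEL data of type AC are of Hodge type, and all cohomology lies in degrees $[0,2d]$. So Theorem 1 contains the main theorem of [HL].

### 1.2. Previous results

Results of this kind were first proved for unitary groups by Boyer [Bo] and Caraiani–Scholze [CS1, CS2]. They were extended by Koshikawa [Ko] and Santos [Sa], and to Hilbert modular varieties by Caraiani–Tamiozzo [CT].

Hamann and Lee [HL] treat generic $\mathfrak m$ and PEL data for which $G$ is built from $\mathrm{GL}_n$, odd unitary groups, $\mathrm{GU}_2$ and $\mathrm{GSp}_4$. They impose conditions on $p$, on $\ell$ and on the boundary. Their proof uses compactified Igusa varieties, Mantovan's formula, the Fargues–Scholze spectral action, geometric Eisenstein series, and comparisons with classical local Langlands correspondences. Further cases are in [DHKZ] and [Pe].

The most general result I know is due to Yang and Zhu [YZ, Theorem 1.5]. It covers abelian type and weakly generic $\mathfrak m$, for $p>2$ and $\ell$ larger than the Coxeter numbers of the simple factors. Their proof avoids the trace formula. It uses Igusa stacks, compactified Igusa varieties and the unipotent categorical local Langlands correspondence.

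### 1.3. What is new

The proof below uses no integral models, Newton strata, Igusa varieties, shtukas or $\mathrm{Bun}_G$, and no local Langlands correspondence beyond the Satake isomorphism. Its geometric inputs are the three results in §2. Two of them belong to $p$-adic Hodge theory and do not involve $\ell$. The third is Artin vanishing. Its representation-theoretic inputs are classical and are listed in §5.

The proof also removes, for Hodge type, the restrictions on $p$ and $\ell$ in [HL] and [YZ]. We do not treat abelian type, or the results of those papers on local categories of sheaves.

The new intermediate statement involves no Hecke operators. Fix a Hodge embedding $\mathbf G\subset \mathrm{GSp}_N\subset\mathrm{GL}_N$ and a character $\psi:\mathbb Q_p\to\Lambda^\times$ with kernel $\mathbb Z_p$. For $m\geq1$ put
$$\Gamma_m=G(\mathbb Q_p)\cap(1+p^mM_N(\mathbb Z_p)).$$
For a regular nilpotent element $\xi\in\mathfrak g=\operatorname{Lie}G(\mathbb Q_p)$, put
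$$\psi_{\xi,n}(g)=\psi\big(p^{-7n}\operatorname{tr}(\xi g)\big).$$
We have $\operatorname{tr}\xi=0$, and $gh-1\equiv(g-1)+(h-1)\pmod{p^{2m}}$ on $\Gamma_m$. So for each fixed $c$, the function $\psi_{\xi,n}$ is a character of $\Gamma_{4n-c}$ once $n$ is large.

Call a smooth $\Lambda$-representation of $G(\mathbb Q_p)$ **degenerate** if, for every regular nilpotent $\xi$, its $(\Gamma_{4n},\psi_{\xi,n})$-eigenspace is zero for all large $n$. Since $\Gamma_{4n}$ is pro-$p$, this property passes to subquotients.

**Theorem 2.** *Let $(\mathbf G,\mathsf X)$ be of Hodge type. For $i<d$, the admissible representation $V^i=\varinjlim_m H^i(\mathrm{Sh}_{K^p\Gamma_m},\Lambda)$ is degenerate.*

The idea is stationary phase. On a small polydisc, the local system attached to $\psi_{\xi,n}$ is the Kummer sheaf of an affine-linear function. The geometric Sen operator shows that this sheaf is nontrivial, hence acyclic, unless the Hodge–Tate period is near the unique point of the flag variety whose parabolic contains $\xi$.

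Several ideas are borrowed.

- Characters like $\psi_{\xi,n}$ were used by Rodier [Ro] and Mœglin–Waldspurger [MW] to detect Whittaker models.
- Applying Artin vanishing over affinoids of the flag variety comes from [CS1].
- The geometric Sen operator was used for $p$-adic coefficients in [Pa], [RC1] and [LP]. Here it plays the role of K. Kato's refined Swan conductor.
- Lemma 4 is a variant of Tate's normalized trace argument.
- Lemma 6 is a modular case of S. Kato's irreducibility criterion [Ka]. Enlarging the centre, as in §5, is also done in [HL].

## 2. Geometric inputs

The eigenspace in Theorem 2 is the $i$-th cohomology of a rank one local system on $\mathrm{Sh}_{K^p\Gamma_{4n}}$. By Hochschild–Serre, its vanishing for all $i<d$ passes from an open normal subgroup of $K^p$ to $K^p$. So in §§2–4 we assume that $K^p$ lies in a principal congruence subgroup of $\mathrm{GSp}_N$ of level at least $3$.

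Fix $\mathbb C\cong\mathbb C_p$ and $\mathbb Z_p(1)\cong\mathbb Z_p$. Let $S_m\subset S_m^*$ be the Shimura variety of level $K^p\Gamma_m$ and its minimal compactification, as adic spaces over $\mathbb C_p$. Let
$$\pi:S_\infty=\varprojlim S_m\longrightarrow \mathrm{Fl}$$
be the Hodge–Tate period map [Sc], [CS1, §2]. A point $x$ of the flag variety $\mathrm{Fl}$ corresponds to a parabolic subalgebra $\mathfrak p_x$. Its nilradical $\mathfrak n_x$ has dimension $d$.

**(A) Affinoid neighbourhoods of fibres (Scholze).** *Let $x_0\in\mathrm{Fl}(\mathbb C_p)$. For large $m$ there is an open cover $S_m^*=Z\cup Z'$, with $Z$ affinoid and $Z'$ quasi-compact, such that $\pi$ maps the preimage of $Z'$ in $S_\infty$ into a quasi-compact open $\Omega\subset\mathrm{Fl}\setminus\{x_0\}$.*

Indeed, in the Siegel case $\pi$ extends to the minimal compactification. The flag variety is then covered by affinoids whose preimages come from affinoids at finite level [Sc, Theorems III.3.18 and IV.1.1]. Choose one containing $x_0$. Its complement is quasi-compact, so it lies in a quasi-compact open avoiding $x_0$. The preimage of that open also comes from finite level. Now pull both back along the finite map from $S_m^*$ to the Siegel minimal compactification.

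For the second input, fix $m$ and put $S=S_m$. Let $\bar S$ be a smooth projective toroidal compactification with strict normal crossings boundary.

**(B) The geometric Sen operator (Diao–Lan–Liu–Zhu, Rodríguez Camargo).** *The space $\bar S$ is covered by affinoid opens $Y$ carrying the following data.*

- *An étale map $(T_1,\dots,T_d):Y\to\mathbb A^d$ with $Y\cap S=\{T_1\cdots T_d\neq0\}$. Write $\tilde Y\to Y\cap S$ for the $\Gamma_m\times\mathbb Z_p^d$-torsor obtained from $S_\infty$ by adjoining all $p$-power roots of the $T_i$.*
- *Matrices $\theta_1,\dots,\theta_d\in M_N(\mathcal O(Y))$, linearly independent at every point of $Y$.*
- *A matrix $P\in\mathrm{GL}_N(\hat{\mathcal O}(\tilde Y))$, with $P$ and $P^{-1}$ bounded.*

*At every geometric point $z$ of $\tilde Y$, the matrices $P\theta_iP^{-1}$ form a basis of $\mathfrak n_{\pi(z)}$, and*
$$P\big(z\cdot(g,\gamma)\big)=g^{-1}P(z)\Big(1+\sum_i\gamma_i\theta_i(z)\Big)\qquad(g\in\Gamma_m,\ \gamma\in\mathbb Z_p^d).\tag{1}$$

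We call such a $Y$ a *chart*. An affinoid open subset of a chart is again a chart.

Statement (B) is [RC1, Theorem 1.1.4] in coordinates; see also [RC2, §3.5]. Here is the translation. Let $\mathbb V$ be the local system of the standard representation, and $\mathcal V$ its filtered log connection. Taking $\mathrm{gr}^0$ of the logarithmic de Rham comparison [DLLZ] identifies $\mathbb V\otimes\hat{\mathcal O}$ with the kernel of the Higgs field on $\operatorname{gr}\mathcal V\otimes\mathcal O\mathbb C_{\log}$.

Take a toric coordinate patch $Y$ on which $\operatorname{gr}\mathcal V$ has a basis $e$. Up to sign, $\theta_i$ is the matrix of the Kodaira–Spencer operator of $T_i\partial/\partial T_i$. The Hodge filtration has two steps, so $\theta_i\theta_j=0$. After adjoining roots of the $T_i$, we have $\mathcal O\mathbb C_{\log}=\hat{\mathcal O}[v_1,\dots,v_d]$ with $\gamma v_i=v_i+\gamma_i$. The kernel then has basis $e(1+\sum v_i\theta_i)$.

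Let $P$ express this basis in the tautological basis of $\mathbb V$ at infinite level. This gives (1). The matrix $P$ is invertible on the whole quasi-compact pro-Kummer étale tower over $Y$, boundary included, so $P^{\pm1}$ are bounded. The $P\theta_iP^{-1}$ are, up to sign, the components of the geometric Sen operator. The cited theorem says that they form a basis of $\mathfrak n_{\pi(z)}$.

**(C) Artin vanishing.** *If $Z$ is an affinoid rigid space over $\mathbb C_p$, then $H^i(Z,\Lambda)=0$ for $i>\dim Z$.*

See [BM, Theorem 7.3] and [Ha]. We also use the general formalism of [Hu], including the fact that closed polydiscs over algebraically closed fields have no higher $\Lambda$-cohomology.

## 3. Two lemmas on Kummer theory

Let $C$ be any complete algebraically closed extension of $\mathbb C_p$. Let $\mathbb B_r$ be the polydisc $|t_1|,\dots,|t_d|\le|p|^r$ over $C$. A sheaf is *acyclic* if all its cohomology vanishes, including $H^0$.

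**Lemma 3.**

(a) *A $\mu_{p^h}$-torsor on $\mathbb B_r$ is trivial on $\mathbb B_{r+h+2}$.*

(b) *Let $2s\geq h+2$. A rank one $\Lambda$-local system on $\mathbb B_r$ of order dividing $p^h$ is either trivial or acyclic on $\mathbb B_{r+s}$.*

(c) *A pro-étale $\Gamma_m$-torsor on $\mathbb B_r$ has monodromy in $\Gamma_k$ on $\mathbb B_{r+k+2\lceil\log_2k\rceil}$.*

*Proof.* Line bundles on $\mathbb B_r$ are trivial, so a $\mu_{p^h}$-torsor has the form $z^{p^h}=f$ for a unit $f$. Normalize $f(0)=1$. Then $\|f-1\|<1$. Let $\lambda$ be the linear term of $f$. On $\mathbb B_{r+s}$ we have
$$\|f-1\|\le|p|^s,\qquad \|f/(1+\lambda)-1\|\le|p|^{2s}.$$
A function within $|p|^{h+2}$ of $1$ is a $p^h$-th power, by $\log$ and $\exp$. This proves (a).

For (b), the second estimate lets us replace $f$ by $1+\lambda$. After a linear change of coordinates, $\lambda=at_1$. If $a=0$, the torsor is trivial. Otherwise its total space is the product of a polydisc with a set $\{z:|z^{p^h}-1|\le\epsilon\}$, which is a finite disjoint union of closed discs. So the total space has no higher cohomology.

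Since $\ell\neq p$, our local system is a direct summand of the pushforward of $\Lambda$ from the total space. It therefore has no higher cohomology. If it is nontrivial, it has no $H^0$ either.

For (c), use induction on $k$, the case $k=1$ being clear. Put $j=\lceil k/2\rceil$. The group $\Gamma_j/\Gamma_k$ is abelian and killed by $p^{k-j}$. By (a), moving the monodromy from $\Gamma_j$ into $\Gamma_k$ increases the index of the polydisc by at most $k-j+2$. Finally, $\lceil\log_2 j\rceil=\lceil\log_2k\rceil-1$. ∎

We will use Ax's estimate [Ax]:

> Let $E$ be a complete nonarchimedean extension of $\mathbb Q_p$, let $\eta\in\hat{\bar E}$, and let $\epsilon>0$. If $|\sigma\eta-\eta|\le\epsilon$ for all $\sigma\in\mathrm{Gal}_E$, then some $\eta_0\in E$ satisfies $|\eta-\eta_0|\le|p|^{-2}\epsilon$.

Let $F$ be the completion of $C(u_1,\dots,u_d)$ for the Gauss norm in the variables $x_i=(u_i-1)/p$. Let $\kappa_i:\mathrm{Gal}_F\to\mathbb Z_p$ be the Kummer character of $u_i$.

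**Lemma 4.** *Let $b_1,\dots,b_d\in F$, $\eta\in\hat{\bar F}$ and $\epsilon>0$. Suppose that*
$$\Big|\sum_i b_i\kappa_i(\sigma)-(\sigma\eta-\eta)\Big|\le\epsilon\qquad\text{for all }\sigma\in\mathrm{Gal}_F.$$
*Then $\max_i|b_i|\le|p|^{-d-3}\epsilon$.*

*Proof.* Put $q=p^{d+3}$, $z_i=u_i^{1/q}-1$ and $E=F(z_1,\dots,z_d)$. The equation $(1+z_i)^q=1+px_i$ shows that $|z_i|^q=|p|$, and that $z_i/p^{1/q}$ reduces to a $q$-th root of $\bar x_i$. Hence $[E:F]=q^d$, and the monomials $\prod z_i^{e_i}$ with $0\le e_i<q$ form an orthogonal basis of $E$ over $F$.

Each of these monomials has absolute value at least $|p|^d$. The normalized trace $\tau=q^{-d}\operatorname{Tr}_{E/F}$ sends each to $\pm1$, as one sees by expanding in the $u_i^{1/q}$. Therefore
$$|\tau(x)|\le|p|^{-d}|x|\qquad(x\in E).$$

Suppose the lemma fails. After scaling and renumbering, $b_1=1$, all $|b_i|\le1$, and $\epsilon\le|q|$. Then $|\sigma\eta-\eta|\le|q|$ on $\mathrm{Gal}_E$. Ax's estimate gives $\eta_0\in E$ with $|\eta-\eta_0|\le|p|^{d+1}$.

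Choose $\sigma$ with $(\kappa_i(\sigma))_i\equiv(1,0,\dots,0)\pmod q$. The element $x=1-(\sigma\eta_0-\eta_0)$ of $E$ has $|x|\le|p|^{d+1}$ and $\tau(x)=1$. This contradicts the bound on $\tau$. ∎

## 4. Proof of Theorem 2

Fix a regular nilpotent $\xi$. The trace form is nondegenerate on $\mathfrak g^{\rm der}$, so $\operatorname{tr}(\xi\,\cdot)$ vanishes on $\mathfrak n_x$ exactly when $\xi\in\mathfrak p_x$. A regular nilpotent element lies in a unique Borel subalgebra, hence in a unique parabolic of each type. So this happens at exactly one point $x_0\in\mathrm{Fl}$.

Apply (A) to $x_0$, and fix the resulting $m,Z,Z',\Omega$. Put $S=S_m$, and let $h:\bar S\to S_m^*$ be the natural map. For large $n$, take the rank one local system on $S_{4n}$ defined by $\psi_{\xi,n}$, and let $\mathcal L_n$ be its pushforward to $S$. We write $j_!$ for extension by zero to either compactification.

**Proposition 5.** *If $Y\subset h^{-1}(Z')$ is a chart, then $R\Gamma(Y,j_!\mathcal L_n)=0$ for all large $n$.*

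*Proof.* All constants below depend only on the chart and on $\xi$. This includes those implicit in $O(\cdot)$ and in "large $n$".

*Step 1: a lower bound.* The linear form $\operatorname{tr}(\xi\,\cdot)$ on $\mathfrak n_x$ is nonzero for all $x\in\Omega$. By quasi-compactness, its norm is bounded below on $\Omega$. Likewise $\|\sum c_i\theta_i\|/\max|c_i|$ is bounded below on $Y$.

Since $P^{\pm1}$ are bounded, unit vectors of $\mathfrak n_{\pi(z)}$ therefore have bounded coordinates in the basis $P\theta_iP^{-1}$. So there is $\epsilon_0>0$ such that
$$\max_i|\operatorname{tr}(\xi P\theta_iP^{-1})|\geq\epsilon_0\quad\text{at all rank one points of }\tilde Y.\tag{2}$$

*Step 2: reduction to polydiscs.* The commuting derivations $\partial_i=T_i\partial/\partial T_i$ of the Banach algebra $\mathcal O(Y)$ are bounded. So for some $r$, the series $\exp(\sum t_i\partial_i)$ converges and defines a map
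$$a:\mathbb B_r\times Y\to Y,\qquad a(0,y)=y,\qquad T_i(a(t,y))=\exp(t_i)\,T_i(y).$$
Restrict $a$ to $\mathbb B_{6n}\times Y$. Since $a$ has the section $t=0$, the complex $R\Gamma(Y,j_!\mathcal L_n)$ is a direct summand of $R\Gamma(\mathbb B_{6n}\times Y,a^*j_!\mathcal L_n)$.

It therefore suffices to show that $R\mathrm{pr}_{Y*}a^*j_!\mathcal L_n=0$. The stalk of this complex at a geometric point $y:\operatorname{Spa}(C,C^+)\to Y$ is the cohomology of the fibre [Hu, §2.6]. If $y$ lies in the boundary, the sheaf is zero on that fibre. Otherwise it is a local system on an affinoid, and its cohomology is independent of $C^+$ [Hu, §3.2].

So fix $y\in(Y\cap S)(C)$, and put $a_y=a(\cdot,y):\mathbb B_r\to Y\cap S$. We must show that $a_y^*\mathcal L_n$ is acyclic on $\mathbb B_{6n}$.

*Step 3: reduction to nontriviality.* Put $r_n=r+4n+2\lceil\log_24n\rceil$. By Lemma 3(c), the covering $S_{4n}\to S$ splits over $\mathbb B_{r_n}$. There $a_y^*\mathcal L_n$ is a direct sum of rank one local systems, one for each lift $\mathbb B_{r_n}\to S_{4n}$.

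Each summand has order dividing $p^{3n+O(1)}$. Since $2(6n-r_n)=4n-O(\log n)$, Lemma 3(b) applies for large $n$. It remains to show that each summand is nontrivial on $\mathbb B_{6n}$.

*Step 4: nontriviality.* Suppose that the summand of some lift is trivial on $\mathbb B_{6n}$. Let $F$ be as in Lemma 4, and consider the $F$-point $t_i=p^{6n}\log u_i$ of $\mathbb B_{6n}$. Its image in $Y$ has coordinates $T_i(y)u_i^{p^{6n}}$.

Choose $z\in\tilde Y(\hat{\bar F})$ above this point and compatible with the given lift. Then
$$\sigma z=z\cdot\big(\rho(\sigma),\,p^{6n}\kappa(\sigma)\big)\qquad(\sigma\in\mathrm{Gal}_F),$$
where $\rho(\sigma)\in\Gamma_{4n}$ and $\kappa=(\kappa_i)_i$. Triviality of the summand gives
$$\operatorname{tr}\big(\xi(\rho(\sigma)-1)\big)\in p^{7n}\mathbb Z_p.\tag{3}$$

Write $P$ and $\theta_i$ for their values at $z$. Note that $\theta_i\in M_N(F)$. Equation (1) becomes
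$$\rho(\sigma)\,\sigma(P)=P\Big(1+p^{6n}\sum_i\kappa_i(\sigma)\theta_i\Big).\tag{4}$$
In particular, $\sigma P-P=O(p^{4n})$. Ax's estimate gives $P_0\in M_N(F)$ with $P-P_0=O(p^{4n})$. For large $n$, the matrix $P_0$ has a bounded inverse, and $P=(1+Q)P_0$ with $Q=O(p^{4n})$.

Substitute this in (4), multiply on the right by $P_0^{-1}$, and expand:
$$(\rho(\sigma)-1)+(\sigma Q-Q)=p^{6n}\sum_i\kappa_i(\sigma)P_0\theta_iP_0^{-1}+O(p^{8n}).$$
Put $b_i=\operatorname{tr}(\xi P_0\theta_iP_0^{-1})\in F$ and $\eta=p^{-6n}\operatorname{tr}(\xi Q)$. Applying $p^{-6n}\operatorname{tr}(\xi\,\cdot)$ and using (3), we get
$$\sum_ib_i\kappa_i(\sigma)=\sigma\eta-\eta+O(p^n).$$
Lemma 4 gives $b_i=O(p^n)$. Hence $\operatorname{tr}(\xi P\theta_iP^{-1})=O(p^n)$ for every $i$. For large $n$ this contradicts (2). ∎

*Proof of Theorem 2.* Each of $h^{-1}(Z')$ and $h^{-1}(Z\cap Z')$ is a finite union of charts, and intersections of charts are charts. By Proposition 5, the sheaf $j_!\mathcal L_n$ is acyclic on both for large $n$. Comparison with algebraic cohomology, Mayer–Vietoris, and proper base change along $h$ give
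$$R\Gamma_c(\mathrm{Sh}_{K^p\Gamma_m},\mathcal L_n)=R\Gamma(\bar S,j_!\mathcal L_n)=R\Gamma(h^{-1}(Z),j_!\mathcal L_n)=R\Gamma(Z,j_!\mathcal L_n).$$

Let $Z_n$ be the preimage of $Z$ under the finite map $S^*_{8n}\to S_m^*$. For large $n$, the character $\psi_{\xi,n}$ factors through the $p$-group $\Gamma_{4n}/\Gamma_{8n}$. So the last complex is a direct summand of $R\Gamma(Z_n,j_!\Lambda)$.

The space $Z_n$ is affinoid of dimension $d$. Its intersection with the boundary is affinoid of dimension less than $d$. By (C) and excision, $H^i(Z_n,j_!\Lambda)=0$ for $i>d$.

Poincaré duality now gives $H^i(\mathrm{Sh}_{K^p\Gamma_m},\mathcal L_n^\vee)=0$ for $i<d$. This group is the $(\Gamma_{4n},\psi_{\xi,n})$-eigenspace of $V^i$. The convention for attaching local systems to characters does not matter, since $\psi_{-\xi,n}=\psi_{\xi,n}^{-1}$. ∎

## 5. Hecke eigenvalues of degenerate representations

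In this section $G$ is unramified, and we identify groups with their $\mathbb Q_p$-points. Choose a Borel subgroup $B=TU$ of the reductive model defined by $K$. Let $I\subset K$ be the corresponding Iwahori subgroup and $I^+$ its pro-$p$ radical. Let $W$ be the relative Weyl group and $\delta$ the modulus character of $B$.

Let $X_*=T/(T\cap K)$ be the lattice of rational cocharacters of $T$. Put $R=\Lambda[X_*]$, with basis $e^\lambda$ and involution $\overline{e^\lambda}=e^{-\lambda}$. The Satake isomorphism identifies the spherical Hecke algebra with $R^W$. A homomorphism $\chi:R\to\Lambda$ is an unramified character of $T$, and $i(\chi)$ denotes its normalized induction to $G$.

### 5.1. The operator $\mathcal D$

Let $a$ be an indivisible positive relative root. Its rank one group is isogenous to $\operatorname{Res}_{L/\mathbb Q_p}\mathrm{SL}_2$ or $\operatorname{Res}_{L/\mathbb Q_p}\mathrm{SU}_3$. Let $q_a$ be the size of the residue field of $L$. In the two cases put, respectively,
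$$\nu_a=1-q_a^{-1}e^{-a^\vee},\qquad \nu_a=(1-q_a^{-2}e^{-a^\vee/2})(1+q_a^{-1}e^{-a^\vee/2}).$$
Define
$$\nu=\prod_a\nu_a,\qquad\Delta=\prod_a(1-e^{-a^\vee}),\qquad\mathcal D=\nu\bar\nu\in R^W.$$

Consider a Galois orbit of $k$ absolute coroots with sum $\beta$. Let $\chi$ be the character corresponding to $\phi_{\mathfrak m}$. On the summand of $\hat{\mathfrak g}/\hat{\mathfrak t}$ given by this orbit,
$$\det(1-p^{-1}\mathrm{Frob})=1-\varepsilon p^{-k}\chi(e^\beta).$$
Here $\varepsilon=-1$ for the highest and lowest roots of an $\mathrm{SU}_3$, and $\varepsilon=1$ otherwise. As the orbit varies, these are exactly the factors of $\chi(\mathcal D)$. Local Tate duality therefore gives
$$\mathfrak m\text{ is weakly generic}\iff\mathcal D\notin\mathfrak m.\tag{5}$$
Since $\bar{\mathcal D}=\mathcal D$, this does not depend on the normalization of class field theory.

### 5.2. Classical facts

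Let $\mathcal H$ be the Iwahori–Hecke algebra, with $I$ of volume $1$. Its element $1_K$ acts on $I$-fixed vectors by $v\mapsto\sum_{k\in K/I}kv$. Put $q=p^{\dim U}$ and
$$\partial(f)=\sum_{w\in W}w(f/\Delta).$$
By Weyl's formulas, $\partial$ is an $R^W$-linear map $R\to R^W$ with $\partial(1)=1$.

The following facts hold with coefficients in $\mathbb Z[p^{\pm1/2}]$, and the resulting identities specialize to $\Lambda$. For (H1) and (H2), see [Lu, §3], [Ma, Chapters 4–5] and [Ca]. The split case is also explained in [HKP].

**(H1) Bernstein.** There is an embedding $R\subset\mathcal H$ with $e^\lambda=\delta^{1/2}(\lambda(p))\,1_{I\lambda(p)I}$ for dominant $\lambda$. The subring $R^W$ is central. It acts on $K$-fixed vectors through the Satake isomorphism, and on $i(\chi)^I$ through $\chi$.

**(H2) Macdonald.** The $\mathcal H$-module $\mathcal H1_K=R1_K$ is faithful, and
$$1_Kf1_K=q\,\partial(\nu f)1_K\qquad(f\in R).$$

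**(H3) Pittie–Steinberg.** Suppose that $X_*$ surjects onto the corresponding lattice for $G^{\rm ad}$, which is the weight lattice of the root system $\{\pm a^\vee\}$. Then there are $a_j,b_j\in R$ such that $f=\sum_ja_j\partial(b_jf)$ for all $f\in R$.

For (H3), take Steinberg's basis $(b_j)$ of $R$ over $R^W$ [St]. The determinant $\det(w(b_j))$ is a unit times $\Delta^{|W|/2}$. So the matrix $(\partial(b_ib_j))$ is invertible, and we take $(a_j)$ to be the dual basis. Compare [KL, §1].

**Lemma 6.** *If the centre of $G$ is an induced torus and $\chi(\mathcal D)\neq0$, then $M=i(\chi)^I$ is a simple $\mathcal H$-module.*

*Proof.* By Hilbert 90, (H3) applies. Work first over $\mathbb Z[p^{\pm1/2}]$. By (H2) and (H3), the elements $\sum_ja_j1_Kb_j$ and $q\nu$ act in the same way on $R1_K$. By faithfulness they are equal, and so they are also equal over $\Lambda$.

The element $\nu$ divides $\mathcal D$, so it is invertible on every subquotient of $M$. Thus $1_K$ is nonzero on every nonzero subquotient. But $1_KM$ lies in the line $i(\chi)^K$. So a nonzero submodule $M'$ contains $1_KM$. Then $1_K$ kills $M/M'$, which forces $M'=M$. ∎

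### 5.3. The local statement

**Proposition 7.** *If $V$ is admissible and degenerate, then $\mathcal D$ acts nilpotently on $H^s(K,V)$ for every $s$.*

*Proof.* For dominant $\lambda$, put $t=\lambda(p)$ and $U_0=U\cap K$, and define
$$u_\lambda=\delta^{1/2}(t)\sum_{x\in U_0/tU_0t^{-1}}xt.$$
This operator acts on $V^{I^+}$, functorially in $V$. It commutes with the finite abelian group $A=I/I^+$. It restricts to $e^\lambda$ on $V^I$, and it induces $\delta^{-1/2}(t)\,t$ on the Jacquet module $V_U$.

*Step 1: $\mathcal D$ is nilpotent on $V^I$.* Suppose not. Then $V^I$ contains an $R$-eigenvector $v$ whose character $\chi$ satisfies $\chi(\mathcal D)\ne0$.

By Jacquet's lemma [Vi, II.3], the map $V^{I^+}\to(V_U)^{T\cap I^+}$ is onto, and each vector in its kernel is killed by some $u_\lambda$. So $v$ has nonzero image. Thus $\chi\delta^{1/2}$ occurs in the finite-dimensional $T$-module $(V_U)^{T\cap I^+}$. Since $T$ is abelian, it also occurs as a quotient. Frobenius reciprocity gives a map $V\to i(\chi)$ that is nonzero on $V^{I^+}$. Its image $V'$ is degenerate.

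Embed the centre $Z_G$ in an unramified induced torus $Z_1$, and put $\tilde G=(G\times Z_1)/Z_G$. This group has centre $Z_1$ and the same derived group as $G$. Extend $\chi$ to an unramified character $\tilde\chi$ of its maximal torus.

Restriction of functions identifies $i(\tilde\chi)$ with $i(\chi)$. It identifies $i(\tilde\chi)^{\tilde I}$ with $i(\chi)^{I^+}$, since both have dimension $|W|$. By Lemma 6 for $\tilde G$, the $\tilde G$-translates of $V'$ span a space containing $i(\chi)^{I^+}$. So there are finitely many $g_j\in\tilde G$ such that the $G$-representation
$$V''=\sum_jg_jV'$$
contains $i(\chi)^{I^+}$.

In particular, $V''$ contains a nonzero $I$-fixed function supported on $Bw_0I$, where $w_0$ is the longest element of $W$. Let $\bar U$ be opposite to $U$. The $w_0$-translate of this function is supported in $B\bar U$, and restricts on $\bar U$ to a multiple of the characteristic function of $\bar U\cap K$. Translating by $T\bar U$, we see that $V''$ contains every element of $i(\chi)$ supported in $B\bar U$.

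Choose a regular nilpotent $\xi\in\operatorname{Lie}U$, and choose $c\geq0$ with $g_j\Gamma_{4n}g_j^{-1}\subset\Gamma_{4n-c}$ for all $j$ and all large $n$. Triangularizing $B$ shows that $\operatorname{tr}(\xi b)=0$ for $b\in B$. Hence, for large $n$, the formula
$$bk\longmapsto(\chi\delta^{1/2})(b)\,\psi_{\xi,n}(k)\qquad(b\in B,\ k\in\Gamma_{4n-c})$$
defines an element of $i(\chi)$ supported on $B\Gamma_{4n-c}\subset B\bar U$. It is a $(\Gamma_{4n-c},\psi_{\xi,n})$-eigenvector in $V''$.

Taking eigenspaces for a pro-$p$ group is exact, so some $g_jV'$ contains such an eigenvector. Conjugation by $g_j$ agrees with conjugation by an element of $G(\overline{\mathbb Q}_p)$, so it preserves the trace pairing. Therefore $V'$ contains a $(\Gamma_{4n},\psi_{\xi_j,n})$-eigenvector, where $\xi_j=\operatorname{Ad}(g_j)^{-1}\xi$. Some $j$ occurs for infinitely many $n$. This contradicts the degeneracy of $V'$.

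*Step 2: $\mathcal D$ is nilpotent on $H^s(I,V)$.* Choose $\mu$ such that $e^\mu\mathcal D=\sum c_\lambda e^\lambda$ involves only dominant $\lambda$. Put $u=\sum c_\lambda u_\lambda$.

Since $I^+$ is pro-$p$, we have $H^s(I,V)=H^s(A,V^{I^+})$. Applying $u$ to an injective resolution of $V$ shows that $e^\mu\mathcal D$ acts on this group through the action of $u$ on $V^{I^+}$.

Write $V^{I^+}=V_0\oplus V_1$ as $A$-modules, with $u$ nilpotent on $V_0$ and invertible on $V_1$. By Step 1, $V_1^A=0$. An $\ell$-group acting on a nonzero $\Lambda$-vector space has a nonzero fixed vector. So the prime-to-$\ell$ part of $A$ already has no invariants in $V_1$, and $H^*(A,V_1)=0$.

Thus $e^\mu\mathcal D$ is nilpotent on $H^s(I,V)$. So is $\mathcal D$, because $e^\mu$ is a unit of $R$.

*Step 3: from $I$ to $K$.* View $\mathcal H1_K$ inside $\Lambda[G/K]$, where $1_K$ is the universal $K$-fixed vector. Apply (H2) with $f=\bar\nu\mathcal D^j$. For every $K$-fixed vector $v$ in any smooth representation, we get
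$$\sum_{k\in K/I}k\,\bar\nu\mathcal D^jv=q\,\mathcal D^{j+1}v.$$
Applying this to an injective resolution of $V$ gives
$$q\,\mathcal D^{j+1}=\operatorname{cor}_I^K\circ\,\bar\nu\mathcal D^j\circ\operatorname{res}^K_I\quad\text{on }H^s(K,V).$$
The right side vanishes for large $j$, by Step 2. Since $q$ is a power of $p$, the proposition follows. ∎

## 6. Proof of Theorem 1

The Hochschild–Serre spectral sequence
$$H^s(K,V^t)\Longrightarrow H^{s+t}(\mathrm{Sh}_{K^pK},\Lambda)$$
is equivariant for the spherical Hecke algebra. By Theorem 2 and Proposition 7, $\mathcal D$ is nilpotent on every term with $t<d$. Hence it is nilpotent on $H^i(\mathrm{Sh}_{K^pK},\Lambda)$ for $i<d$.

Under Poincaré duality, the adjoint of $[KgK]$ is $[Kg^{-1}K]$. On $R^W$ this is the involution $f\mapsto\bar f$, which fixes $\mathcal D$. So $\mathcal D$ is also nilpotent on $H_c^i(\mathrm{Sh}_{K^pK},\Lambda)$ for $i>d$.

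If $\mathfrak m$ is weakly generic, then $\mathcal D\notin\mathfrak m$ by (5). The localizations of these groups at $\mathfrak m$ are therefore zero. ∎
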